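# Sum-of-squares lower bounds for planted clique within logarithmic factors of √n

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every fixed $r$, sum-of-squares (SoS) proofs of degree $2r$ cannot refute the existence of a clique of size $c_r\sqrt{n/\log n}$ in $G(n,1/2)$. For growing $r$ we prove the same for cliques of size $\sqrt n\,(r/\log n)^{O(r)}$. Both results hold with the exact size axiom. Beyond degree four, the best previous bound was $\sqrt n\,2^{-O(\sqrt{r\log n})}$.

## 1. Results

Let $G\sim G(n,1/2)$. Logarithms are to base 2, and polynomials are reduced modulo $x_i^2-x_i$. Write $x_S=\prod_{i\in S}x_i$ and $N=\sum_i x_i$.

A *clique functional of degree $2r$* is a linear functional $\Lambda$ on polynomials of degree at most $2r$ such that:

- $\Lambda(1)=1$;
- $\Lambda(x_S)=0$ whenever $S$ is not a clique of $G$;
- $\Lambda(f^2)\ge0$ whenever $\deg f\le r$.

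It has *size $k$* if $\Lambda((N-k)f)=0$ whenever $\deg f<2r$.

A functional of size $k$ is a dual certificate in the sense of Meka, Potechin and Wigderson [1]. It shows that the $k$-clique axioms have no SoS refutation of degree $2r$, and that the $r$-round relaxation has value at least $k$. It stays valid when edges are added, so it also applies to graphs with a planted clique.

**Previous work.**

- The main theorem of [1] gives $k=(\sqrt n/\log n)^{1/r}/C^r$.
- At degree four, this was improved to $\tilde\Omega(n^{1/3})$ [2], then to $\tilde\Omega(\sqrt n)$ [3], and recently to $\Omega(\sqrt n)$ [4].
- For general degree, the best bound is $\sqrt n\,2^{-O(\sqrt{r\log n})}$, due to Barak, Hopkins, Kelner, Kothari, Moitra and Potechin [5]. For $k=n^{1/2-\varepsilon}$ this means degree $\Omega(\varepsilon^2\log n)$. Their functional has large $\Lambda(N)$ but does not satisfy the size axiom.
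- With the size axiom, Pang [6] obtained degree $\Omega(\varepsilon^2\log n/\log\log n)$.
- In the other direction, Feige and Krauthgamer [7] showed that $r$ rounds certify an upper bound of order $\sqrt n/2^{\Omega(r)}$.

**Theorem 1.** For every fixed $r$ there is $c_r>0$ such that, with high probability, $G$ has a clique functional of degree $2r$ and size $k$ for every positive integer
$$k\le c_r\sqrt{n/\log n}.$$

**Theorem 2.** There is an absolute constant $C$ such that, for any $r=r(n)$ with $1\le r\le\frac18\log n$, with high probability $G$ has a clique functional of degree $2r$ and size $k$ for every positive integer
$$k\le\sqrt n\,(r/\log n)^{Cr}.$$

At every constant degree at least six, Theorem 1 reduces the gap to the upper bound from $2^{\Theta(\sqrt{\log n})}$ to $O(\sqrt{\log n})$.

Theorem 2 improves on [5] for all $r=o(\log n)$. For $k=n^{1/2-\varepsilon}$ it gives degree $\Omega(\varepsilon\log n/\log(1/\varepsilon))$, against the upper bound $O(\varepsilon\log n)$. In particular it removes the $\log\log n$ loss in [6]. We do not remove the remaining factors $\sqrt{\log n}$ and $\log(1/\varepsilon)$.

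**Method.** As in [5], $\Lambda(x_S)$ is a sum of Fourier characters of graphs containing $S$, and we cut these graphs at minimum vertex separators. We do not use pseudo-calibration. The vertices outside $S$ are instead *auxiliary*: they carry a large weight and are only partially correlated with the clique. This is in the spirit of the degree-four correction in [3].

For Theorem 1 we find a finite family of graphs that is closed under the required gluing, so there is no truncation error. For Theorem 2 we make the correlations weak enough to sum over all graphs on $\log n$ vertices, and we recover positivity by polynomial extrapolation. We also use graph matrices [8], the connected truncation of [9], and the positivity and linear independence of homomorphism densities [10].

## 2. Making the size exact

From now on $d=2r$. The next lemma uses the certificate of [1], with its clique counts replaced by pseudo-moments. Write $(a)_t=a(a-1)\cdots(a-t+1)$.

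**Lemma 3.** Let $\Lambda$ be a clique functional of degree $2d$, and let $\bar k>0$ satisfy
$$\Lambda\big((N-\bar k)^2f^2\big)\le(\bar k/2)^2\,\Lambda(f^2)\qquad(\deg f<d).\tag{1}$$
Then there is a clique functional of degree $2r$ and size $k$ whenever $2r\le k\le\bar k/2-r$.

*Proof.* By Cauchy–Schwarz and (1), $\Lambda(Nf^2)\ge\frac{\bar k}2\Lambda(f^2)$ for $\deg f<d$. Put $M=N-k-r$. Then $\Lambda(M^jg^2)\ge0$ whenever $\lfloor j/2\rfloor+\deg g<2r$. For $s=|S|\le 2r$ define
$$\Lambda'(x_S)=(k)_s\,\Lambda\big(x_S\,(N-s)_{2r-s}\big).$$

This vanishes on non-cliques. The identity $\sum_{j\notin S}x_{S\cup\{j\}}=(N-s)x_S$ gives $\Lambda'((N-k)x_S)=0$ for $s<2r$. Also $\Lambda'(1)>0$, because $(N)_{2r}$ is a polynomial in $M$ with positive coefficients.

By the same identity, every polynomial of degree at most $r$ is a homogeneous polynomial of degree $r$ plus $(N-k)g$, with $\deg g<r$. So it suffices to check positivity for $f=\sum_{|I|=r}f_Ix_I$. Vandermonde's identity gives
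$$(k)_{2r-\ell}\,(N-2r+\ell)_\ell=\sum_t\binom\ell t(k)_{2r-t}\,(N-k)_t.$$
Applying this with $\ell=|I\cap J|$ yields
$$\Lambda'(f^2)=\sum_{t\le r}(k)_{2r-t}\sum_{|T|=t}\Lambda\Big((N-k)_t\Big(\sum_{I\supseteq T}f_Ix_I\Big)^2\Big).$$
Every term is nonnegative, since $(N-k)_t$ has nonnegative coefficients in $M$ for $t\le r$. Now normalize $\Lambda'$. ∎

For $k<2r\le\frac14\log n$, the graph has an actual $k$-clique with high probability. It therefore remains to construct functionals satisfying (1). We will take
$$p=\lambda/\sqrt n,\qquad \bar k=pn$$
for a suitable $\lambda<1$.

Let $\bar f$ denote $f$ with its non-clique monomials deleted. Since $\Lambda(f^2)=\Lambda(\bar f^2)$, we may assume $f=\bar f$ when proving positivity and (1).

## 3. Graph matrices

Put $G_{ij}=1$ on edges and $G_{ij}=-1$ on non-edges. For a graph $\alpha$ with vertices in $[n]$, put $\chi_\alpha=\prod_{ij\in E(\alpha)}G_{ij}$. An *$A$–$A'$ separator* is a vertex set meeting every path from $A$ to $A'$, including one-vertex paths.

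Let $\gamma$ be a graph on $v$ vertices. Let $A,A'$ be vertex subsets such that every isolated vertex lies in $A\cup A'$, and let $s$ be the minimum size of an $A$–$A'$ separator. The *graph matrix* $M_\gamma$ has rows indexed by injections $A\to[n]$ and columns indexed by injections $A'\to[n]$. Each entry is $\sum_\varphi\chi_{\varphi(\gamma)}$, summed over the injections $\varphi:V(\gamma)\to[n]$ extending both.

The following bound is of the type proved in [8]. We include a proof to get the uniformity we need.

**Lemma 4.** With high probability, for all such $(\gamma,A,A')$ with $v\le4\log n$,
$$\|M_\gamma\|\le\big(O(v^2n\log n)\big)^{(v-s)/2}.$$

*Proof.* If $v=s$, then $M_\gamma$ is a signed permutation matrix. Otherwise let $q=\lceil3v\log n\rceil$.

The trace of $(M_\gamma M_\gamma^{\mathsf T})^q$ is a sum over labelings of $2q$ copies of $\gamma$, glued in a cycle alternately along $A'$ and $A$. The glued graph has
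$$T=q(2v-|A|-|A'|)+|A\cap A'|\le2q(v-s)+|A|$$
vertices.

Consider a labeling whose term has nonzero expectation. Call the labels on the boundary between copies $2q$ and $1$ *initial*. A vertex of a copy is *old* if its label is initial or occurs in an earlier copy. It is *recurrent* if its label is initial or occurs in a later copy.

In each copy, one boundary is old and the other is recurrent. Each labeled edge also occurs in another copy, so its ends are both old or both recurrent. Hence every vertex is old or recurrent, and the vertices that are both form a separator.

A non-initial label is not old in its first copy and not recurrent in its last copy, and these two copies differ. So there are at most $q(v-s)$ non-initial labels.

At most $\binom Tjn^jT^{T-j}$ labelings use $j$ labels. As $T\le n$, the expected trace is at most $(2n)^v(4nT)^{q(v-s)}$. Markov's inequality gives
$$\Pr\big[\|M_\gamma\|>2(4nT)^{(v-s)/2}\big]\le(2n)^v4^{-q}\le n^{-4v}.$$
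There are at most $2^{v^2/2}4^v\le n^{3v}$ triples on $v$ vertices, and $T=O(v^2\log n)$. A union bound finishes the proof. ∎

Fix a graph $G$ satisfying Lemma 4, with $n$ large. The rest of the argument is deterministic.

## 4. Cutting graphs at separators

A *left graph* $\sigma:U\to R$ is a graph with $U,R\subseteq V(\sigma)$ and *interior* $P=V(\sigma)\setminus R$ such that:

- **(L1)** no edge lies inside $R$;
- **(L2)** every vertex of $P$ is joined to $U$ by a path in $P$;
- **(L3)** every $U$–$R$ separator other than $R$ has more than $|R|$ vertices.

Thus either $|U|>|R|$, or $U=R$ and $P=\emptyset$. By (L3), every vertex of $R$ lies in $U$ or has a neighbour in $P$. Edges inside $U$ do not affect (L2) or (L3).

A graph $\gamma$ is *glued* to $\sigma$ if $V(\gamma)\cap V(\sigma)=R$.

**Lemma 5.**

(a) Let $\gamma$ be glued to $\sigma:U\to R$, and let $Y\subseteq V(\gamma)$. The minimum $U$–$Y$ separators of $\sigma\cup\gamma$ are exactly the minimum $R$–$Y$ separators of $\gamma$.

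(b) Let $U,Y\subseteq V(\alpha)$. There is a unique decomposition $\alpha=\sigma\cup\gamma$ in which $\gamma$ is glued to a left graph $\sigma:U\to R$, $Y\subseteq V(\gamma)$, and $R$ is a minimum $R$–$Y$ separator of $\gamma$.

(c) Let $\gamma$ be glued to $\sigma:U\to R$, and let $J,R'\subseteq V(\gamma)$. Then $\sigma\cup\gamma$ is a left graph $U\cup J\to R'$ if and only if $\gamma$ is a left graph $R\cup J\to R'$.

*Proof.* (a) Every $R$–$Y$ separator of $\gamma$ separates $U$ from $Y$. Conversely, let $X$ separate $U$ from $Y$. Let $R_0$ be the set of vertices of $R\setminus X$ that cannot be reached from $U$ in $\sigma-X$. Then:

- $X'=(X\cap V(\gamma))\cup R_0$ separates $R$ from $Y$ in $\gamma$;
- $X''=(X\cap P)\cup(R\setminus R_0)$ separates $U$ from $R$ in $\sigma$.

Since $|X'|+|X''|=|X|+|R|$, (L3) gives $|X|\ge|X'|$. Equality forces $X''=R$, and hence $X=X'$.

(b) Let $P(X)$ be the set reachable from $U$ in $\alpha-X$. Choose a minimum $U$–$Y$ separator $R$ with $P=P(R)$ smallest. Let $\sigma$ have vertex set $P\cup R$ and the edges meeting $P$, and let $\gamma=\alpha-P$.

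Any $U$–$R$ separator $X$ of $\sigma$ is a $U$–$Y$ separator with $P(X)\subseteq P\setminus X$. So $|X|\le|R|$ forces $X=R$, which proves (L3). By (a), $R$ is a minimum separator of $\gamma$.

Given two such decompositions, (a) shows that $R_2$ avoids $P_1$. Then (L2) gives $P_1\subseteq P(R_2)=P_2$. By symmetry $P_1=P_2$, and the interior determines the decomposition.

(c) Adding the vertices of $J\setminus R$ to $\sigma$ gives a left graph $U\cup J\to R\cup J$, so we may assume $J=\emptyset$. The equivalence for (L3) is (a). For (L1) it holds because every edge of $\sigma$ meets $P$. For (L2) it holds because every vertex of $\sigma$ is joined to $U$ by a path whose other vertices lie in $P$. ∎

We use Lemma 5 in three ways. In each, $V=V(\gamma)$, and $P,P'$ are the interiors of $\sigma,\sigma'$.

**(D1)** Let $\alpha$ contain $U\cup U'$, with every component meeting $U\cup U'$. Apply (b) from both sides and use (a). This writes $\alpha$ uniquely as $\sigma\cup\gamma\cup\sigma'$, where:

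- $\sigma:U\to R$ and $\sigma':U'\to R'$ are left graphs;
- $R$ and $R'$ are both minimum $R$–$R'$ separators of $\gamma$;
- every component of $\gamma$ meets $R\cup R'$;
- $P,P',V$ are pairwise disjoint.

Every such triple occurs. We expand the last condition by inclusion–exclusion:
$$\mathbf 1[P,P',V\text{ pairwise disjoint}]=\sum_{\substack{Z\subseteq P,\ Z'\subseteq P'\\ Z\setminus V=Z'\setminus V}}(-1)^{|Z|+|Z'\cap V|}.\tag{2}$$

**(D2)** Let $Z'\ne\emptyset$. By (b) and (c), left graphs $U\to R'$ whose interior contains $Z'$ correspond bijectively to glued pairs of left graphs $\sigma:U\to R$ and $\gamma:R\to R'$ such that $Z'\subseteq V\setminus R'$ and $R$ is a minimum $R$–$(R'\cup Z')$ separator of $\gamma$.

**(D3)** Likewise, left graphs $U\cup\{i\}\to R'$ correspond bijectively to glued pairs of left graphs $\sigma:U\to R$ and $\gamma:R\cup\{i\}\to R'$ such that $R$ is a minimum $R$–$(R'\cup\{i\})$ separator of $\gamma$. Here we put $Z'=\emptyset$.

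In (D2) and (D3) we expand the gluing condition as
$$\mathbf 1[P\cap V=\emptyset]=\sum_{Z\subseteq P\cap V}(-1)^{|Z|}.\tag{3}$$

Suppose in (D3) that $i$ is isolated and lies outside $R\cup R'$. Then $\gamma-i$ is a left graph in which $R$ is a minimum separator, so $R=R'$ and $V=R\cup\{i\}$. If also $Z=\emptyset$, we call this term *free*.

Every term that is not free defines a graph matrix with $A=R\cup Z$ and $A'=R'\cup Z'$. The vertices of $Z\setminus V$ are added as isolated vertices of $A\cap A'$, which does not change the exponent in Lemma 4.

Let $v=|V|$, let $s$ be the minimum size of an $(A\cap V)$–$(A'\cap V)$ separator of $\gamma$, and put $h=v-\frac12(|R|+|R'|)$. Then $|V\setminus(R\cap R')|\le2h$, and
$$p^hn^{(v-s)/2}=\lambda^hn^{(|R|+|R'|-2s)/4}\le\begin{cases}\lambda^h&\text{in (D1)},\\ \lambda^hn^{-(|R|-|R'|)/4}&\text{in (D2)},\\ \lambda^hn^{1/4}&\text{in (D3)}.\end{cases}\tag{4}$$

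Indeed, in (D1) we have $s\ge|R|=|R'|$, and in (D2) we have $s\ge|R|>|R'|$.

In (D3), $|R|$ and $|R'|$ differ by at most one. If $i\in R'$, then $s\ge|R|$. If $i\notin R'$, then for any $R$–$R'$ separator $X$, (L3) applied to $X\cup\{i\}$ gives $|X|\ge|R'|$. Hence $s\ge\min(|R|,|R'|)$ in both cases.

## 5. Proof of Theorem 1

In this section $d$ is fixed. We choose a large constant $K$, then a small constant $\eta$, and put $\lambda=\eta/\sqrt{\log n}$. Implied constants may depend on $d$ and $K$, but not on $\eta$.

### 5.1 A finite family closed under gluing

Let $\partial C$ be the set of vertices outside $C$ that have a neighbour in $C$. Call $(\alpha,S)$ *thin* if
$$|C|<4^{|\partial C|}\quad\text{for all }C\subseteq V(\alpha)\setminus S.$$
Then $|V(\alpha)\setminus S|<4^{|S|}$, and every component meets $S$. Edges inside $S$ do not affect thinness.

A left graph $\sigma:U\to R$ is *thin* if $(\sigma,U\cup R)$ is thin. In (D1)–(D3), the pieces $\sigma,\sigma'$ of a thin graph are thin, because their interior vertices keep the same neighbours. The following converse is the key fact.

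**Lemma 6.** In (D1), if $V=R=R'$ and $\sigma,\sigma'$ are thin, then $(\alpha,U\cup U')$ is thin.

*Proof.* Let $C$ avoid $U\cup U'$. Write $C_0,C_1,C_2$ for its intersections with $R,P,P'$, and put $t=|\partial C|$. If $C=C_1$ or $C=C_2$, we are done.

Otherwise, consider $X=(R\setminus C_0)\cup(\partial C\cap P')$. It separates $U'$ from $R$ in $\sigma'$. It also differs from $R$: either $C_0\neq\emptyset$, or $C_2\ne\emptyset$ and (L2) gives $\partial C\cap P'\ne\emptyset$. By (L3),
$$|\partial C\cap P'|>|C_0|.$$
Since $\partial C_1\subseteq(\partial C\setminus P')\cup C_0$, it follows that $|\partial C_1|\le t-1$. By symmetry $|\partial C_2|\le t-1$. Also $|C_0|\le t-1$. Therefore $|C|<2\cdot4^{t-1}+t-1\le4^t$. ∎

### 5.2 The functional

Take $q=2d+4^{2d}$ *clique colours* and $q$ *auxiliary colours*. Let $H$ be a random symmetric matrix indexed by colours. It equals $1$ on pairs of clique colours. Its other entries are independent and uniform on $[-\frac12,\frac12]$.

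Give the vertices of $S$ independent uniform clique colours $c_i$, and give all other vertices independent uniform auxiliary colours. Define
$$\Lambda(x_S)=\sum_{\alpha:\ (\alpha,S)\text{ thin}}p^{|V(\alpha)|}K^{|V(\alpha)\setminus S|}\,\chi_\alpha\;\mathbb E\prod_{ij\in E(\alpha)}H(c_i,c_j),$$
where $S\subseteq V(\alpha)\subseteq[n]$.

We have $\Lambda(1)=1$. Summing over the edges inside $S$ produces the factor $\prod_{ij\subseteq S}(1+G_{ij})$, so $\Lambda$ vanishes on non-cliques.

### 5.3 States

Consider triples $(\sigma,U,Z)$, where $\sigma:U\to R$ is thin, $|U|\le d$ and $Z\subseteq P$. *Reduce* a triple by deleting the edges inside $U$, and then deleting the isolated vertices of $U\setminus(R\cup Z)$.

Two triples with the same $R$ and $Z$ are equivalent if their reductions are isomorphic by a map that fixes $R\cup Z$ pointwise and respects $U$. A *state* $\xi$ is an equivalence class. It determines $R$, $Z$ and $R^*(\xi)=U\cap R$.

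For $f=\sum_Uf_Ux_U$ of degree at most $d$, put
$$y^f(\xi)=\sum_{(\sigma,U,Z)\in\xi}f_U\,p^{|P|+|R|/2}\chi_\sigma.$$
We use the Euclidean norm on functions of states. Let $\Pi$ project onto the states with $Z=\emptyset$.

If $R^*(\xi)$ is not a clique, then $y^{\bar f}(\xi)=0$. If it is a clique, then a non-clique $U$ contributes zero to $y^f(\xi)$: pair up the graphs $\sigma$ with and without a fixed non-edge of $G$ inside $U$. Hence
$$|y^{\bar f}(\xi)|\le|y^f(\xi)|.\tag{5}$$

From now on $f=\bar f$ and $y=y^f$.

In (D1), the coefficient of $\sigma\cup\gamma\cup\sigma'$, apart from its power of $p$, depends on $\sigma,\sigma'$ only through their classes with $Z=\emptyset$. The same is true of the state of $\sigma\cup\gamma$ in (D2) and (D3). When pieces overlap, we define these quantities using disjoint copies of the interiors.

After inserting (2) or (3), we can therefore sum over each state. What remains is a sum over $O(1)$ isomorphism types of $(\xi,\gamma,\xi')$. Each type that is not free is a graph matrix with coefficient $O(p^h)$. By Lemma 4, it contributes a form or operator of norm
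$$O\big(p^h(n\log n)^{(v-s)/2}\big).\tag{6}$$

### 5.4 Positivity

Decomposition (D2) expresses $(1-\Pi)y$ linearly in terms of $y$. By (4) and (6),
$$\|(1-\Pi)y\|\le n^{-1/4+o(1)}\|y\|.\tag{7}$$

Now expand $\Lambda(f^2)$ using (D1). Since $v-s\le h$, the terms with $h\ge1$ total $O(\eta)\|y\|^2$. The terms with $h=0$ have $V=R=R'$ and $Z=Z'$. Those with $Z\ne\emptyset$ total $o(1)\|y\|^2$, by (7).

It remains to treat $h=0$ and $Z=Z'=\emptyset$. By Lemma 6, thinness imposes no joint condition on $\xi$ and $\xi'$. Fix $R$ and put
$$z(\xi)=K^{|P\setminus U|+|R\setminus R^*(\xi)|/2}\,y(\xi).$$
The contribution of $R$ is
$$\sum_{\xi,\xi'}K^{-|R^*(\xi)\triangle R^*(\xi')|/2}\,\mathcal K(\xi,\xi')\,z(\xi)z(\xi'),\tag{8}$$
where the dimension and entries of $\mathcal K$ are bounded in terms of $d$ alone. Only states whose $R^*$ is a clique contribute. When $R^*(\xi)=R^*(\xi')$,
$$\mathcal K(\xi,\xi')=\mathbb E_{H,c_R}\Big[\phi_\xi\,\phi_{\xi'}\prod_{ij\subseteq R}\big(1+H(c_i,c_j)G_{ij}\big)\Big],\qquad \phi_\xi=\mathbb E_{c_P}\prod_{ij\in E(\sigma)}H(c_i,c_j).$$
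The product over pairs in $R$ is at least $2^{-d^2}$.

For fixed $R$ and $R^*$, the functions $\phi_\xi$ are linearly independent. To see this, fix an injective colouring $c_R$ and suppose there is a linear relation. Among the states occurring in it, take one whose reduced graph has the largest interior. Colour this graph injectively, extending $c_R$.

Every interior vertex has an edge, and every edge has an auxiliary end. So the resulting monomial in the random entries of $H$ involves $|P|$ colours not used on $R$. Any reduced graph in the relation that produces this monomial must also be coloured injectively, and then the monomial identifies its state. The monomial cannot cancel, which is a contradiction.

Up to relabeling, there are finitely many Gram matrices of the functions $\phi_\xi$. So the blocks of $\mathcal K$ with a fixed clique $R^*$ have least eigenvalue at least some $c_0(d)>0$. The other blocks in (8) carry a factor of at most $K^{-1/2}$.

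Choose $K$ so that (8) is at least $\frac{c_0}2\sum z(\xi)^2\ge\frac{c_0}2\sum y(\xi)^2$. Then choose $\eta$ small. We obtain
$$\Lambda(f^2)=\Theta(\|\Pi y\|^2)=\Theta(\|y\|^2).\tag{9}$$
In particular, $\Lambda$ is a clique functional.

### 5.5 Concentration of $N$

Let $\deg f<d$ and $g=(N-pn)f$. Apply (D3) to $Nf=\sum_{U,i}f_Ux_{U\cup\{i\}}$.

At a state $\xi$ with $Z=\emptyset$, the free terms contribute $p(n-|R|)\,y(\xi)$ to $y^{Nf}(\xi)$. By (4) and (6), the other terms have total norm at most $n^{1/4+o(1)}\|y\|$. Thus $\|\Pi y^g\|\le n^{1/4+o(1)}\|y\|$.

By (5) and (9), $\Lambda(g^2)\le n^{1/2+o(1)}\Lambda(f^2)$. This gives (1) with $\bar k=\eta\sqrt{n/\log n}$, and Lemma 3 proves Theorem 1. ∎

## 6. Proof of Theorem 2

In this section implied constants are absolute. Put $\tau=\lceil\log n\rceil$ and $\rho=d/\log n\le\frac14$. For a large absolute constant $C_1$, set
$$X=\rho^{-C_1d},\qquad\theta=X^{-1},\qquad\kappa=X^4,\qquad K=X^6,\qquad\lambda=X^{-30}.$$
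We have $\rho^{-d}\ge\max(4^d,\log n)$. So $X$ absorbs any fixed expression of the form $2^{O(d)}\rho^{-O(d)}(\log n)^{O(1)}$. Also $\theta\le2^{-8d}$ and $\theta=o(1)$.

Take $C=600C_1$. Every $k$ in Theorem 2 then satisfies $k\le\lambda^{10}\sqrt n$. We may assume $\lambda\ge n^{-1/20}$, since otherwise there is no such $k$. Then $k\le pn/2-r$, so it suffices to construct a clique functional satisfying (1).

### 6.1 The functional

An *auxiliary colour* is a uniformly random point $(t,b)\in\Omega=(0,1)\times[-\rho,\rho]$. We call $t$ its *time* and $b$ its *bias*. The *clique colour* is $*=(1,1)$.

Let $H(c,c')$ be the bias of the earlier of the two colours, with $H(*,*)=1$. Other ties have probability zero. Thus $|H|\le\rho$ unless both colours are $*$. For a coloured graph put
$$\operatorname{wt}(\alpha)=\chi_\alpha\prod_{ij\in E(\alpha)}H(c_i,c_j).$$

Define
$$\Lambda(x_S)=\sum_\alpha p^{|V(\alpha)|}K^{|V(\alpha)\setminus S|}\;\mathbb E\operatorname{wt}(\alpha).$$
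The sum is over graphs with $S\subseteq V(\alpha)\subseteq[n]$ and $|V(\alpha)|\le\tau$, all of whose components meet $S$. Vertices of $S$ have colour $*$, and the others have independent auxiliary colours. As before, $\Lambda(1)=1$ and $\Lambda$ vanishes on non-cliques.

### 6.2 States

A *state* is now a triple $\xi=(R,c,Z)$. Here $R,Z\subseteq[n]$ are disjoint, $|R|\le d$, $|Z|\le\tau$, and $c$ labels each vertex of $R$ by an element of $\Omega\cup\{\mathsf u,\mathsf f\}$. Both $\mathsf u$ and $\mathsf f$ stand for the colour $*$. The label $\mathsf u$ marks vertices of $U$, and $\mathsf f$ marks the other vertices of colour $*$.

We integrate over states using the uniform probability measure on $\Omega$ and counting measure on all discrete data. Put $\|y\|^2=\int w(\xi)\,y(\xi)^2\,d\xi$, where
$$w(\xi)=K^{|c^{-1}(\Omega)|}\,\kappa^{|c^{-1}(\mathsf f)|+|Z|}\prod_{ij\subseteq R}w_{ij},\qquad w_{ij}=\begin{cases}2&c_i=c_j=\mathsf u,\\ 1&\mathsf f\in\{c_i,c_j\},\\ 1+H(c_i,c_j)G_{ij}&\text{otherwise}.\end{cases}$$
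Every $w_{ij}$ lies in $[\frac12,2]$. Let $\Pi$ project onto the states with $Z=\emptyset$ and no label $\mathsf f$.

For $\deg f\le d$ and $0\le m\le\tau$, define
$$y^f_m(\xi)=p^{m+|R|/2}\sum_{U:\ U\cap R=c^{-1}(\mathsf u)}f_U\sum_{\substack{\sigma:U\to R\\ |P|=m,\ Z\subseteq P}}K^{|P\setminus U|}\;\mathbb E\operatorname{wt}(\sigma).$$
Here $U$ has colour $*$, $R$ is coloured by $c$, and the expectation is over the auxiliary colours on $P\setminus U$. Write $y^f_{\le t}=\sum_{m\le t}y^f_m$ and $y^f=y^f_{\le\tau}$.

Inequality (5) holds by the same argument as before. From now on $f=\bar f$, and we drop the superscript $f$. Then $y_m(\xi)=0$ unless $c^{-1}(\mathsf u)$ is a clique.

### 6.3 A norm estimate

A *diagram* consists of a coloured graph $\gamma$ on $V\subseteq[n]$ and two states $\xi,\xi'$, with $R,R'\subseteq V$, whose labels agree with the colouring. We use the following notation.

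- The *inert* set is $I=\{i\in R\cap R':c_i=c'_i\}$, and $w_I=w(I,c|_I,\emptyset)$.
- The other vertices of $V\cup Z\cup Z'$ are *active*. Their number is $a$.
- $\delta_\xi$ is $|Z|$ plus the number of labels $\mathsf f$ of $\xi$ outside $I$, and $\delta=\delta_\xi+\delta_{\xi'}$.
- $A,A',v,s$ are as in Section 4.

We require $Z\setminus V=Z'\setminus V$ and $|V\cup Z\cup Z'|\le2\tau$. We also require that at most $2d+1$ vertices have colour $*$, that no edge lies inside $I$, and that every isolated vertex lies in $A\cup A'$. Diagrams are integrated in the same way as states.

**Lemma 7.** Let $\beta$ be a function on diagrams with exactly $a$ active vertices, invariant under permutations of $[n]$. Suppose $|\beta|\le\zeta\,\kappa^{\delta/2}n^{-(v-s)/2}$.

(i) The bilinear form $\int\beta\operatorname{wt}(\gamma)\,w_I\,y(\xi)\,y'(\xi')$ has norm at most $\zeta X^a$.

(ii) The operator $(Ty)(\xi')=\int\beta\operatorname{wt}(\gamma)\,y(\xi)$, integrated over the diagrams with second state $\xi'$, has norm at most $\zeta X^{8a}$.

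*Proof.* For $a=0$ both are diagonal and the claim is immediate. Let $a\ge1$.

Number the inert vertices and the active vertices. Each diagram has $|I|!\,a!$ numberings. A *pattern* records $|I|$, the edges, and the discrete data of the active vertices: their membership in $V,R,R',Z,Z'$, whether they are auxiliary, and their labels $\mathsf u,\mathsf f$.

Call an edge *weak* if it has an active auxiliary end. Every edge has an active end. So at most $2\tau a$ pairs can be weak edges, and at most $(3d+1)a$ pairs can be other edges. Hence
$$\sum_{\text{patterns}}\rho^{\#\text{weak edges}}\le(d+1)\Big(O(1)\cdot2^{3d+1}(1+\rho)^{2\tau}\Big)^a\le2^{O(da)}.\tag{10}$$

Fix a pattern, the auxiliary colours, and the inert labels. The sum over embeddings into $[n]$ is $\beta\prod H$ times a graph matrix, evaluated on the vectors $\sqrt{w_I}\,y(\xi)$ and $\sqrt{w_I}\,y'(\xi')$. Since $v-s\le a$, Lemma 4 bounds the norm of this matrix by $(\log n)^{O(a)}n^{(v-s)/2}$.

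Now integrate over the colours and inert labels, using Cauchy–Schwarz. A state arises from at most $|A|!\le|I|!\,(2\tau)^a$ orderings, and $w_I\le2^{da}\kappa^{-\delta_\xi}w(\xi)$. So the integrated squared norm of the first vector is at most
$$|I|!\,(2\tau\cdot2^d)^a\,\kappa^{-\delta_\xi}\|y\|^2.$$
The corresponding bound holds for the second vector. The factors $|I|!$, $\kappa^{\delta/2}$ and $n^{(v-s)/2}$ cancel, and (10) gives (i).

For (ii), the form $\langle Ty,y'\rangle$ has $w(\xi')$ in place of $w_I$. This multiplies each entry of the second vector by $w(\xi')/w_I\le(2^dK)^a\le X^{7a}$. ∎

### 6.4 Positivity

**Step 1: the vectors $y_m$ decay.** View $f$ as a function on the states $(U,\mathsf u,\emptyset)$, and let $D$ be multiplication by $p^{-|R|/2}$. Then $Dy_0=f$.

For $m\ge1$, the map $f\mapsto Dy_m$ has the form in Lemma 7(ii), with $\gamma=\sigma$. Here $|\beta|\le(Kp)^m$, $v-s\le m$ and $a\le2m$. Therefore
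$$\|Dy_m\|\le2(K\lambda X^{16})^m\|f\|\le\theta^m\|f\|.$$
It follows that $\|y\|\ge p^{d/2}\|Dy\|\ge n^{-d}\|f\|$, and so
$$\|y_m\|\le n^d\theta^m\|y\|.\tag{11}$$
Thus $\|y_{\le\tau-j}\|\le(1+2n^d\theta^{\tau-j+1})\|y\|$. Since $\theta^\tau\le n^{-8d}$,
$$\sum_{j=1}^\tau\theta^j\|y_{\le\tau-j}\|=O(\theta)\|y\|.\tag{12}$$

**Step 2: states with $Z\ne\emptyset$ are negligible.** Apply (D2) and (3), and group the terms by $j=v-|R'|\ge1$. On states with $Z'\neq\emptyset$ this gives an identity
$$y=\sum_{j=1}^\tau T_j\,y_{\le\tau-j}.$$

The diagrams of $T_j$ are labeled as follows. A vertex of $R\cap R'$ has the same label in both states. A vertex of $R\setminus R'$ is auxiliary or $\mathsf u$. A vertex of $R'\setminus R$ is auxiliary or $\mathsf f$. All other vertices of $V$ are auxiliary.

The coefficient is $\pm p^h$, times a factor $K$ for each auxiliary vertex of $V\setminus R'$. We have $h=j-\frac12(|R|-|R'|)$ and $n^{-1/4}\le\lambda^{1/2}$. So (4) allows $\zeta=(K\lambda)^j$. Also $a\le2h\le2j$.

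Lemma 7(ii) gives $\|T_j\|\le\theta^j$. By (12), the part of $y$ on states with $Z\neq\emptyset$ has norm $O(\theta)\|y\|$.

**Step 3: states with a label $\mathsf f$ are negligible.** For a polynomial $\phi$ of degree at most $\ell$,
$$\phi(1)^2\le(\ell+1)^2\int_0^1\phi^2,\qquad\phi(1)^2\le(\ell+1)^2(2/\rho)^{2\ell}\,\frac1{2\rho}\int_{-\rho}^\rho\phi^2.\tag{13}$$
Both follow by expanding in Legendre polynomials $L_j$ and applying Cauchy–Schwarz. We use $L_j(1)=1$ and $|L_j(x)|\le(2x)^j$ for $x\ge1$.

Take $\xi=(R,c,\emptyset)$ with $c_i=\mathsf f$. Let $J$ be its set of auxiliary vertices, with colours $(t_j,b_j)$. For $(t,b)\in\Omega$, form a state $\xi_{t,b}$ by giving $i$ the label $(t,b)$ and replacing each $t_j$ by $t\,t_j$. Put $\Psi(t,b)=y(\xi_{t,b})$. The sums defining $y(\xi)$ and $y(\xi_{t,b})$ run over the same pairs $(U,\sigma)$.

In each term, split $P\setminus U$ into the set $P_1$ of vertices earlier than $t$ and the set $P_2$ of vertices later than $t$. This split has probability $t^{|P_1|}(1-t)^{|P_2|}$. Given the split, the distribution of the order of all the times does not depend on $t$. So $\Psi$ is a polynomial of degree at most $\tau$ in $t$.

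At $t=1$, only the splits with $P_2=\emptyset$ survive. Then $b$ appears only on edges from $i$ to $U$. Hence $\Psi(1,b)$ has degree at most $d$ in $b$, and $\Psi(1,1)=y(\xi)$.

Apply the second inequality of (13) to $\Psi(1,b)$, and then the first to $t^{|J|}\Psi(t,b)$. Using $t^{2|J|}\le t^{|J|}$, we get
$$y(\xi)^2\le Y\;\mathbb E_b\int_0^1t^{|J|}\,y(\xi_{t,b})^2\,dt,\qquad Y=(d+1)^2(\tau+d)^2(2/\rho)^{2d}.$$

The order of the times in $J$ is unchanged, so $w(\xi)\le2^d(\kappa/K)\,w(\xi_{t,b})$. Integrate over the colours of $J$, noting that $t^{|J|}$ is the Jacobian of $(t_j)\mapsto(t\,t_j)$. Then sum over $R$ and the discrete labels. Each resulting state arises from at most $d$ choices of $i$.

So the part of $y$ with $Z=\emptyset$ and some label $\mathsf f$ has squared norm at most $d\,2^dY(\kappa/K)\|y\|^2\le\theta\|y\|^2$. Together with Step 2, this gives
$$\|\Pi y\|^2=(1-O(\theta))\|y\|^2.\tag{14}$$

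**Step 4: the quadratic form.** Apply (D1) and (2) to $\Lambda(f^2)$.

A vertex lying in just one of $R,R'$ is labeled auxiliary or $\mathsf u$. A vertex of $R\cap R'$ either is auxiliary or has labels $(\mathsf u,\mathsf u)$, $(\mathsf u,\mathsf f)$ or $(\mathsf f,\mathsf u)$, according to its membership in $U$ and $U'$. All other vertices of $V$ are auxiliary.

Sum over the edges inside $I$, and include the factors $K$ of the auxiliary vertices of $I$. The result is $w_I$ whenever the $\mathsf u$-vertices of $I$ form a clique, and otherwise $y_m(\xi)=0$. Therefore
$$\Lambda(f^2)=\sum_{m+m'+v\le\tau}Q_v(y_m,y_{m'}),$$
where $Q_v$ is a form as in Lemma 7(i) over diagrams with $|V|=v$. Its coefficient is $\pm p^h$, times a factor $K$ for each active auxiliary vertex.

The set $V\setminus(R\cap R')$ has at most $2h$ vertices and contains all active auxiliary vertices. Every active vertex outside this set contributes to $\delta$, so $\delta\ge a-2h$. By (4) we may take
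$$\zeta=(K^2\lambda)^h\kappa^{h-a/2}\le\theta^hX^{-2a}.$$
The diagrams with given $h$ and $a$ thus contribute a form of norm at most $\theta^{h+a}$. The diagrams with $a=0$ contribute exactly $\langle\Pi y,\Pi y'\rangle$. Since $h\ge v-d$, we conclude that
$$\sum_{v\le\tau}Q_v(y,y)=\|\Pi y\|^2+O(\theta)\|y\|^2,\qquad\|Q_v\|=O(\theta^{v-d}).$$

This sum differs from $\Lambda(f^2)$ by the terms with $m,m',v\le\tau$ and $m+m'+v>\tau$. By (11), those terms total $O(\tau^3n^{2d}\theta^{\tau-d})\|y\|^2$. This is $o(1)\|y\|^2$, because $\theta^{\tau-d}\le n^{-6d}$. Using (14),
$$\Lambda(f^2)=(1+o(1))\|y\|^2=(1+o(1))\|\Pi y\|^2,\tag{15}$$
uniformly in $f$. Hence $\Lambda$ is a clique functional.

### 6.5 Concentration of $N$

Let $\deg f<d$ and $g=(N-pn)f$. Apply (D3) and (3) to $Nf$, again grouping by $j=v-|R'|$. This gives
$$\Pi y^{Nf}=p(n-|R|)\,\Pi y_{\le\tau-1}+\sum_{j=0}^\tau T'_j\,y_{\le\tau-j},$$
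where the first summand collects the free terms.

The diagrams of $T'_j$ are labeled as in Step 2, except at the vertex $i$, which has colour $*$. If $i\in R$, its label in $\xi$ is $\mathsf u$ or $\mathsf f$. If $i\in R'$, its label in $\xi'$ is $\mathsf u$.

A diagram arises from at most $2d+1$ choices of $i$, so $|\beta|\le(2d+1)K^jp^h$. Here $|h-j|\le\frac12$ and $a\le2h+1\le2j+2$. By (4) and Lemma 7(ii),
$$\|T'_j\|\le2(2d+1)\,K^j\lambda^{j-1/2}n^{1/4}X^{16j+16}\le n^{1/4}\lambda^{-2}\theta^j.$$

Subtract $pn\,\Pi y$, and use (11) and (12). Since $\lambda\ge n^{-1/20}$,
$$\|\Pi y^g\|\le pd\,\|y_{\le\tau-1}\|+pn\,\|y_\tau\|+O(n^{1/4}\lambda^{-2})\|y\|=o(pn)\,\|y\|.$$
By (5) and (15), $\Lambda(g^2)\le o((pn)^2)\,\Lambda(f^2)$. This gives (1), and Lemma 3 proves Theorem 2. ∎

## References

1. R. Meka, A. Potechin, A. Wigderson. Sum-of-squares lower bounds for planted clique. STOC 2015. arXiv:1503.06447.
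2. Y. Deshpande, A. Montanari. Improved sum-of-squares lower bounds for hidden clique and hidden submatrix problems. COLT 2015.
3. S. Hopkins, P. Kothari, A. Potechin, P. Raghavendra, T. Schramm. On the integrality gap of degree-4 sum of squares for planted clique. SODA 2016. See arXiv:1507.05230 and arXiv:1507.05136.
4. Sharp norms from finite structure: graph matrices and structured chaoses. arXiv:2609.14266, 2026.
5. B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra, A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. SIAM J. Comput. 48 (2019), 687–735.
6. S. Pang. SOS lower bound for exact planted clique. CCC 2021. ECCC TR21-070.
7. U. Feige, R. Krauthgamer. The probable value of the Lovász–Schrijver relaxations for maximum independent set. SIAM J. Comput. 32 (2003), 345–370.
8. K. Ahn, D. Medarametla, A. Potechin. Graph matrices: norm bounds and applications. arXiv:1604.03423.
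9. C. Jones, A. Potechin, G. Rajendran, M. Tulsiani, J. Xu. Sum-of-squares lower bounds for sparse independent set. FOCS 2021. arXiv:2111.09250.
10. L. Lovász. *Large Networks and Graph Limits.* American Mathematical Society, 2012.
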